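\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{conj}[definition]{Conjecture}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lem}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mad}{\textup{Mad}}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Multiplicatively badly approximable matrices: the critical logarithmic exponent for every shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\|x\|$ be the distance between $x\in\R$ and $\Z$. For $m+n\geq 3$ and an arbitrary shift $\gamma\in\R^m$, we study the matrices $A\in\R^{m\times n}$, with rows $A_i$, such that
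$$\liminf_{|q|\to\infty}\ \Pi(q)\,(\log\Pi(q))^{\lambda}\prod_{i=1}^m\|A_iq+\gamma_i\|>0,\qquad \Pi(q)=\prod_{j=1}^n\max\{1,|q_j|\},\quad q\in\Z^n.$$
Fregoli showed that they exist for $\lambda=m+n-1$. We prove that they form a set of full Hausdorff dimension if and only if $\lambda\geq m+n-2$. At the critical exponent, and for small $c$, the set where the lower limit is at least $c$ has codimension comparable to $c$, uniformly in $\gamma$. No Diophantine condition is imposed on the shift. The proof rests on a spectral gap for a copy of $\textup{SL}_2(\R)$ which controls many weights at once.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
We fix positive integers $m,n$ with $N:=m+n\geq 3$. Unless otherwise stated, all constants, including those implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on $m$ and $n$. We write $|\cdot|$ for the largest modulus of an entry of a vector or matrix, and $\Sigma t$ for the sum of the entries of a vector $t$. Distances refer to $|\cdot|$. Cubes are closed and have edges parallel to the axes, and a dyadic cube of generation $k$ has edge $2^{-k}$. We put $\T:=(\R/\Z)^{m\times n}$, and we denote Lebesgue measure by $\Vol$, Hausdorff dimension by $\dim$, and packing dimension by $\dim_P$. Finally, $\|x\|:=\textup{dist}(x,\Z)$, $\log^*x:=\log\max\{e,x\}$, and $\Pi(q):=\prod_j\max\{1,|q_j|\}$.

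\subsection{Background}
For $\gamma\in\R^m$ and $\lambda\in\R$ let
$$\Mad^\lambda(m,n,\gamma):=\Big\{A\in\R^{m\times n}:\liminf_{|q|\to\infty}\Pi(q)(\log\Pi(q))^\lambda\prod_{i=1}^m\|A_iq+\gamma_i\|>0\Big\},$$
where $A_i$ is the $i$-th row of $A$ and $q\in\Z^n$. By the Borel--Cantelli lemma this set has full measure when $\lambda>m+n-1$. At the other end, Littlewood's conjecture says that $\Mad^0(2,1,0)$ is empty. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that it has dimension zero. For the exponents in between there is the following prediction \cite{BV}.

\begin{conj}[Badziahin--Velani]\label{conj}
The set $\Mad^\lambda(2,1,0)$ has full Hausdorff dimension for $\lambda\geq1$ and is empty for $\lambda<1$.
\end{conj}

Moshchevitin \cite{Mo} found points in $\Mad^2(2,1,0)$, and Bugeaud and Moshchevitin \cite{BM} showed that this set has full dimension. Badziahin \cite{Ba} replaced the factor $(\log q)^2$ by $\log q\log\log q$.

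For general $m$, $n$ and $\gamma$, Fregoli \cite{Fr} proved that $\Mad^{m+n-1}(m,n,\gamma)$ is dense and is not covered by countably many hyperplanes. He pointed to $m+n-2$ as the expected optimal exponent and asked for a dimension result. Later, Fregoli and Kleinbock \cite{FK} obtained full dimension with the factor $(\log\Pi(q))^{m+n-2}\log\log\Pi(q)$, provided that $\gamma=0$ and $\min\{m,n\}=1$. These two papers are the closest to ours.

\subsection{Main result}
We determine the critical exponent for all $m$, $n$ and $\gamma$. Put
$$\Phi_\gamma(A,q):=\Pi(q)(\log^*\Pi(q))^{m+n-2}\prod_{i=1}^m\|A_iq+\gamma_i\|,\qquad
\mc M(\gamma,c):=\Big\{A:\liminf_{|q|\to\infty}\Phi_\gamma(A,q)\geq c\Big\}.$$

\begin{theorem}\label{thm}
There are constants $c_0,C_1,C_2>0$, depending only on $m$ and $n$, such that the following statements hold for every cube $C\subset\R^{m\times n}$ and every $0<c\leq c_0$.
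\begin{itemize}
\item[$i)$] For all $\gamma\in\R^m$,
$$mn-C_1c\leq\dim\big(C\cap\mc M(\gamma,c)\big)\leq\dim_P\mc M(\gamma,c)\leq mn-C_2c.$$
\item[$ii)$] For every sequence $\gamma^{(0)},\gamma^{(1)},\dotsc$ in $\R^m$, the set $C\cap\bigcap_{\iota\geq0}\mc M(\gamma^{(\iota)},4^{-\iota}c)$ has dimension at least $mn-C_1c$.
\item[$iii)$] If $c$ is small in terms of $m$, $n$ and the edge of $C$, then for all $\gamma\in\R^m$ the set $\{A\in C:\Phi_\gamma(A,q)>c\text{ for all }q\neq0\}$ has dimension at least $mn-C_1c$.
\end{itemize}
\end{theorem}

Part $iii)$ is the direct strengthening of the main proposition of \cite{Fr}. If we let $c\to0$ in $ii)$, and note that $\Mad^\lambda(m,n,\gamma)\subset\mc M(\gamma,c_0)$ for $\lambda<m+n-2$, we obtain the following.

\begin{cor}\label{cor}
For every $\gamma\in\R^m$,
$$\dim\Mad^\lambda(m,n,\gamma)=mn\quad\Longleftrightarrow\quad\lambda\geq m+n-2.$$
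Any countable intersection of the sets $\Mad^{m+n-2}(m,n,\gamma)$ has full dimension in every cube. On the other hand, $\bigcup_{\lambda<m+n-2}\Mad^\lambda(m,n,\gamma)$ has packing dimension at most $mn-C_2c_0$.
\end{cor}

The first half of Conjecture \ref{conj} is a special case. We do not prove the second half, which contains Littlewood's conjecture: below the critical exponent we obtain a definite drop in dimension, not emptiness. For general shifts emptiness is in fact false. If $m\geq2$, $m+n\geq4$ and $\gamma_m\notin\Z$, then Corollary \ref{cor}, applied to matrices with last row zero, gives $\dim\Mad^{m+n-3}(m,n,\gamma)\geq(m-1)n$. Moshchevitin \cite{Mo2} has recently given examples with $\lambda=0$ and no rational dependence.

We now describe the proof. As in \cite{FK}, we split the Diophantine condition into conditions indexed by diagonal matrices. About $k^{N-2}$ of these are decided at the scale $2^{-k}$, and together they exclude a set of measure $O(c)$. We must show that they also exclude only a proportion $O(c)$ of the exponentially small set that has survived the earlier scales. The usual argument of Peres--Schlag type \cite{PS} goes back about $\log k$ scales, and this costs a factor $\log\log\Pi(q)$.

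We use instead that all the conditions at one scale which share a dominant row and column are Lipschitz along the same copy of $\textup{SL}_2(\R)$. So is their union, however irregular it is in other directions. A spectral gap therefore applies to the union, and an induction on scales carries the resulting estimate over to the surviving set. This gives both bounds in Theorem \ref{thm}. The argument is analogous to the spectral estimate for the probability that a walk on an expander avoids a given set \cite{AFWZ}. Mixing was used for dimension bounds in the additive theory in \cite{KM,BK}.

The shift causes a separate difficulty. A Liouville number behaves like a rational at some scales and like a generic number at others, and we need estimates that are uniform across the transition. For this we prove an equidistribution statement, Lemma \ref{lem:fibre}, in the spirit of the theorems of Str\"ombergsson \cite{St} and Kim \cite{Ki}. Like Kim's proof, which follows a strategy from \cite{BFLM}, it plays large Fourier coefficients against the separation of an orbit of the shift.

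\section{Cantor sets and chains}

Throughout, $\delta_0\in(0,1)$ is a sufficiently small constant.

\begin{definition}
Let $0<\delta\leq\delta_0$. A \emph{$\delta$-chain of length $k$} is a decreasing sequence of compact sets $\Omega_j\subset\T$, indexed by the integers $k/2\leq j\leq k$, such that $\Omega_j$ is a union of (possibly overlapping) cubes of edge $2^{-j}$ and
$$\Vol\Omega_j\leq2^{1+\delta(k-j)}\Vol\Omega_k,\qquad\Vol\Omega_k\geq2^{-\delta_0k}.$$
\end{definition}

For a set $E_k\subset\T$ carrying the index $k$, we write $E_k^+$ for its closed $2^{-k}$-neighbourhood. The next statement is a variant of the constructions in \cite{PS,BV,Fr}.

\begin{prop}\label{prop:cantor}
Let $C'\subset\T$ be a dyadic cube of generation $j_0\geq1$, let $0<\delta\leq\delta_0/2$, and let $k_0>2j_0$ be an integer with $2^{-\delta_0k_0/2}\leq\frac12\Vol C'$. Let $E_k\subset\T$ $(k\geq1)$ be sets such that
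\begin{itemize}
\item[$a)$] $\sum_{k<k_0}\Vol E_k^+\leq\frac14\Vol C'$;
\item[$b)$] $\Vol(E_k^+\cap\Omega_k)\leq\frac\delta4\Vol\Omega_k$ for every $\delta$-chain of length $k\geq k_0$.
\end{itemize}
Then $X:=C'\setminus\bigcup_kE_k$ has dimension at least $mn-\delta$.
\end{prop}

\begin{proof}
Suppose not. Then $X$ is null for the $(mn-\delta)$-dimensional Hausdorff measure. So $X\subset\bigcup_{k\geq k_0}X_k$, where $X_k$ is a union of dyadic cubes of generation $k$ and $\Vol X_k^+\leq\frac\delta82^{-\delta k}\Vol C'$. Put $X_k=\emptyset$ for $k<k_0$. Note that $a)$ forces $E_k=\emptyset$ for $k\leq j_0$.

Let $\Omega_{j_0}=C'$, and let $\Omega_k$ be the union of the dyadic cubes of generation $k$ in $\Omega_{k-1}$ that miss $E_k\cup X_k$. By $a)$ we have $\Vol\Omega_{k_0-1}\geq\frac12\Vol C'$. We claim that $\Vol\Omega_k\geq2^{-\delta}\Vol\Omega_{k-1}$ for $k\geq k_0$. If this holds for all smaller indices, then
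$$\Vol\Omega_{k-1}\geq2^{-1-\delta k}\Vol C'\geq2^{-\delta_0k},$$
and $(\dotsc,\Omega_{k-2},\Omega_{k-1},\Omega_{k-1})$ is a $\delta$-chain of length $k$. Each of $E_k^+$ and $X_k^+$ therefore covers a proportion at most $\delta/4$ of $\Omega_{k-1}$. Since $1-\delta/2\geq2^{-\delta}$, the claim follows.

Thus $\bigcap_k\Omega_k$ is non-empty. It lies in $X$ and misses every $X_k$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm}}

Let $\eps>0$ be small, and put $\sigma(T):=T+\lfloor\log_2(T^{N-2}/\eps)\rfloor$. A \emph{time} is a pair $\tau=(t,w)\in\Z_{\geq0}^m\times\Z_{\geq0}^n$ such that $T:=\Sigma w\geq1$ and $\Sigma t=\sigma(T)$. Its \emph{level} is $\max_it_i+\max_jw_j$. We set
$$\Delta(\tau):=2^{\Sigma t-\Sigma w}\asymp T^{N-2}/\eps.$$
Let $E(\tau,\gamma)$ be the set of $A\in\T$ for which some $q\in\Z^n$ satisfies
\begin{equation}\label{eq:event}
\lfloor2^{w_j-1}\rfloor\leq|q_j|<2^{w_j}\quad(1\leq j\leq n),\qquad\|A_iq+\gamma_i\|\leq2^{-t_i}\quad(1\leq i\leq m).
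\end{equation}
Let $E_k(\eps,\gamma)$ be the union of these sets over all times of level $k$. If $\tau$ has level at most $k$, then moving $A$ by at most $2^{-k}$ changes $A_iq$ in \eqref{eq:event} by at most $n2^{-t_i}$.

There is a constant $c_1>0$ such that, for $q\neq0$,
\begin{equation}\label{eq:cover}
\Phi_\gamma(A,q)\leq c_1\eps\quad\Longrightarrow\quad A\in E_k(\eps,\gamma)\text{ for some }k\geq\log_2|q|.
\end{equation}
Indeed, $q$ determines $w$ through \eqref{eq:event}, and $\Pi(q)\asymp2^T$. For small $c_1$ we get $\prod_i\|A_iq+\gamma_i\|\leq2^{-\sigma(T)-m}$. The largest integers $t_i$ (possibly infinite) allowed by \eqref{eq:event} then have sum at least $\sigma(T)$, and we can decrease them until the sum is $\sigma(T)$.

The theorem follows from two lemmas, which are proved in Sections \ref{sec:few} and \ref{sec:many}.

\begin{lem}\label{lem:few}
There is a constant $K$ with the following property. If $\eps$ is small enough and $k\geq\eps^{-1/2}$, then for every $\gamma$ and every $\delta$-chain of length $k$,
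$$\Vol\big(E_k(\eps,\gamma)^+\cap\Omega_k\big)\ll\eps^{1-K\delta}\Vol\Omega_k.$$
\end{lem}

\begin{lem}\label{lem:many}
There are constants $C_3,p_0>0$ with the following property. Let $\eps$ be small enough, let $\gamma\in\R^m$ and $Q_0\geq1$, and let $\Omega_j$ be the closed $2^{-j}$-neighbourhood of
$$X(Q_0):=\{A\in\T:\Phi_\gamma(A,q)\geq C_3\eps\text{ whenever }|q|\geq Q_0\}.$$
If $k$ is large in terms of $\eps$ and $Q_0$, and the $\Omega_j$ form a $\delta_0$-chain of length $k$, then $\Vol\Omega_{k-l}\geq(1+p_0)\Vol\Omega_k$ for some positive integer $l\ll1/\eps$.
\end{lem}

\subsection{The lower bounds}
Choose a dyadic cube $C'\subset C$ of generation at least $1$, with edge comparable to $\min\{1,\textup{edge}(C)\}$, and view it in $\T$. Put $\eps=c/c_1$, $\eps_\iota=4^{-\iota}\eps$ and $\delta=C_1c$, where $C_1$ is a large constant. Once $C_1$ is fixed, we take $c_0$ so small that $\delta\leq\delta_0/2$, $K\delta\leq1/2$ and $\eps^{-K\delta}\leq2$. Then $\sum_\iota\eps_\iota^{1-K\delta}\leq4\eps$.

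For $ii)$, take $k_0$ large in terms of $C'$. Let $E_k$ be the union of the sets $E_k(\eps_\iota,\gamma^{(\iota)})$ over those $\iota$ for which $k\geq\max\{k_0,\eps_\iota^{-1/2}\}$. Condition $a)$ of Proposition \ref{prop:cantor} is trivial, and $b)$ follows from Lemma \ref{lem:few} if $C_1$ is large. Together with \eqref{eq:cover}, this proves $ii)$, and hence the lower bound in $i)$.

For $iii)$, take $E_k=E_k(\eps,\gamma)$ for all $k$, and $k_0=\lceil\eps^{-1/2}\rceil$. Condition $b)$ holds as before. For $q\neq0$ the vector $Aq$ is uniformly distributed modulo $1$, so a time $\tau$ of level $k$ contributes $O(1/\Delta(\tau))$ to $\Vol E_k^+$. There are $O(T^{N-2}\log(1/\eps)^{m-1})$ times with a given $T$, and $T\leq nk$. Hence
$$\sum_{k<k_0}\Vol E_k^+\ll\eps^{1/2}\log(1/\eps)^{m-1}.$$
All the hypotheses of Proposition \ref{prop:cantor} therefore hold when $c$ is small in terms of the edge of $C$.

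\subsection{The upper bound}
Put $\eps=c/(2C_3)$. Modulo $1$, the set $\mc M(\gamma,c)$ is covered by the sets $X(Q_0)$ with $Q_0\in\mathbb N$. So it suffices to bound the upper box dimension of each of these.

Suppose that it exceeds $mn-\delta$, where $0<\delta\leq\delta_0$. Then the sequence $2^{\delta j}\Vol\Omega_j$ is unbounded. Hence there are infinitely many $k$ such that $\Vol\Omega_j\leq2^{\delta(k-j)}\Vol\Omega_k$ for all $0\leq j\leq k$. Since $\Omega_0=\T$, each such $k$ gives a $\delta_0$-chain. Lemma \ref{lem:many} yields $2^{\delta l}\geq1+p_0$ with $l\ll1/\eps$. Thus $\delta\gg c$, which completes the proof. \qed

\section{Functions on the space of grids}\label{sec:grids}

Here we state the estimate from which both lemmas will be deduced.

\subsection{Ordered times}
We call a time \emph{ordered} if $t_1=\max_it_i$ and $w_1=\max_jw_j$. Let $\eps$ be small and let $\tau$ be ordered of level $k\geq\eps^{-1/2}$. Then $T\leq nk$ and $k\leq T+\sigma(T)\leq2T+O(\log k)$. Hence
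\begin{equation}\label{eq:size}
k/3\leq T\leq nk,\qquad t_1,w_1\geq k/(3N),\qquad\Delta(\tau)\asymp k^{N-2}/\eps\leq k^N.
\end{equation}
Define $\pi(\tau)\in\Z^{N-2}$ to be $(t_1,\dotsc,t_{m-1},w_2,\dotsc,w_n)$ if $m\geq2$, and $(t_1,w_2,\dotsc,w_{n-1})$ if $m=1$. Since $1\leq\sigma(T+1)-\sigma(T)\leq N$, ordered times of the same level satisfy
\begin{equation}\label{eq:pi}
|\tau-\tau'|\ll|\pi(\tau)-\pi(\tau')|.
\end{equation}

\subsection{The group}
Write the points of $\R^N$ as $(x,y)\in\R^m\times\R^n$, and let $e_1$ be the first basis vector. Let $H$ be the group of linear maps $(x,y)\mapsto(x',y')$ of the form
\begin{align*}
y_j'&=y_j&&(j\geq2),\\
(x_1',y_1')&=g(x_1,y_1)+(\text{a linear function of }y_2,\dotsc,y_n)&&(g\in\textup{SL}_2(\R)),\\
x_i'&=x_i+(\text{a linear form in }x_1,y_1,\dotsc,y_n)&&(i\geq2).
\end{align*}
Then $H=\textup{SL}_2(\R)\ltimes V$ with $V$ unipotent, and $\Gamma:=H\cap\textup{SL}_N(\Z)$ is a lattice in $H$. The group $H$ contains the maps
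$$u(B):(x,y)\mapsto(x+By,y)\quad(B\in\R^{m\times n}),$$
and the maps $u^-(\omega)$, $\omega\in\R$, which add $\omega x_1$ to $y_1$. Let $S$ be the subgroup of elements of $H$ that are block diagonal with respect to $\R^m\times\R^n$. By the uniqueness of block triangular factorisation and a dimension count, $(\omega,s,A)\mapsto u^-(\omega)su(A)$ is a diffeomorphism from $\R\times S\times\R^{m\times n}$ onto an open subset of $H$. In these coordinates Haar measure has a continuous positive density that does not depend on $\omega$.

For $s\in S$ we have $u(B)s=su(B_s)$, with $B_s$ linear in $B$. Fix a compact neighbourhood $S_0$ of the identity in $S$ on which
$$|s^{\pm1}-I|\leq\frac1{8N(n+3)}\qquad\text{and}\qquad|B|/2\leq|B_s|\leq2|B|.$$
Let $ds$ be a Haar measure on $S$ giving $S_0$ mass $1$.

For an $N\times N$ matrix $J$, let $|J|_k$ be the value of $|\cdot|$ after the upper right $m\times n$ block of $J$ is multiplied by $2^k$ and the lower left block by $2^{-k}$. Put $a_\tau:=\textup{diag}(2^{t_1},\dotsc,2^{t_m},2^{-w_1},\dotsc,2^{-w_n})$. Inspecting the entries, we find the property for which $H$ was chosen: for \emph{every} ordered time $\tau$ of level $k$,
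\begin{equation}\label{eq:conj}
|a_\tau(h-I)a_\tau^{-1}|\leq|h-I|_k\qquad(h\in H).
\end{equation}

\subsection{Averages}
A \emph{grid} is a set $Y=h\Z^N+v$ with $h\in H$ and $v\in\R^N$. Put $Y_\gamma:=\Z^N+(\gamma,0)$, so that $u(A)Y_\gamma=\{(Aq+p+\gamma,q):p\in\Z^m,\ q\in\Z^n\}$.

Fix $\gamma$ and $k$. For a Borel function $F$ from grids to $[0,1]$, a Borel set $\Omega\subset\T$, and $M\geq1$, we define
$$F[s,A]:=F(su(A)Y_\gamma),\qquad PF(s):=\int_\T F[s,A]\,dA,\qquad\nu_\gamma(F,\Omega):=\int_{S_0}\int_\Omega F[s,A]\,dA\,ds,$$
and $\nu_\gamma(F):=\nu_\gamma(F,\T)$. We let $U_MF(Y)$ be the mean of $F(u(B)Y)$ over $|B|\leq M2^{-k}$, and we put
$$\mc D_M(F,\Omega):=\int_{S_0}\int_\Omega\big|U_MF[s,A]-PF(s)\big|\,dA\,ds.$$

Note that $U_MF[s,A]$ is the mean of $F[s,A+B_s]$. In particular $PU_MF=PF$. If $\Omega$ is a union of cubes of edge $M2^{-k}$, then for each $A\in\Omega$ we have $A-B_s\in\Omega$ for a proportion $\gg1$ of the matrices $B$. So in this case
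\begin{equation}\label{eq:smooth}
\nu_\gamma(F,\Omega)\ll\nu_\gamma(U_MF,\Omega).
\end{equation}

We measure the Diophantine quality of $\gamma_1$ by
$$Z(t):=\min_{r\in\Z,\ r\geq1}\max\{r,\,2^t\|r\gamma_1\|\}.$$
This function is non-decreasing, and $1\leq Z(t)\leq2^t$ for $t\geq0$. Let $\theta\in(0,1/(36N^2)]$ be a small constant. We define classes $\mc F(L)$, for $L\geq1$, in two settings.

\smallskip
\emph{The rational setting.} Here $r\gamma_1\in\Z$ for some integer $1\leq r\leq2^{\theta k}$. The class $\mc F(L)$ consists of the functions $F$ such that, for all $h\in H$ and all grids $Y$,
\begin{equation}\label{eq:lip}
|F(hY)-F(Y)|\leq L|h-I|_k.
\end{equation}

\emph{The general setting.} Here $\gamma$ is arbitrary. We fix an ordered time $\tau$ of level $k$ with $w_1\geq k/(3N)$, called the reference time, and put $Z=Z(t_1)$. If $LZ^\theta<\Delta(\tau)$, the class $\mc F(L)$ is empty. Otherwise it consists of the functions satisfying \eqref{eq:lip} and
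\begin{equation}\label{eq:lip2}
|F(Y+v)-F(Y)|\leq LZ^\theta|a_\tau v|\qquad(v\in\R^N).
\end{equation}

For $|B|\leq M2^{-k}$ we have $|u(B)Ju(-B)|_k\ll M^2|J|_k$ and $|a_\tau u(B)v|\ll M|a_\tau v|$. Hence $U_M$ multiplies the constants in \eqref{eq:lip} and \eqref{eq:lip2} by $O(M^2)$.

\begin{lem}\label{lem:transfer}
If $\theta$ and $\delta_0$ are small enough, there are constants $K\in\mathbb N$ and $M_0$ such that the following holds in both settings. Let $M=2^l$ with $l\in\mathbb N$ and $M_0\leq M\leq2^{k/4}$, and let $F\in\mc F(M^{1/K})$. Then every $\delta_0$-chain of length $k$ satisfies
$$\mc D_M(F,\Omega_{k-l})\leq M^{-1/K}\Vol\Omega_k.$$
\end{lem}

The proof is given in Section \ref{sec:transfer}. The lemma remains true when $\theta$ or $\delta_0$ is decreased, and we assume that $NK\delta_0\leq1/2$.

\subsection{Test functions}
Fix a Lipschitz function $\varphi:\R^N\to[0,1]$ that equals $1$ within distance $1/8$ of the set $\{|x|\leq n+2,\ |y|\leq1,\ |y_1|\geq1/2\}$ and vanishes beyond distance $1/4$. For an ordered time $\tau$ of level $k'$, put $f_\tau(Y):=\max_{z\in Y}\varphi(a_\tau z)$. By \eqref{eq:conj} and the choice of $S_0$, the following hold for all $s\in S_0$.
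\begin{itemize}
\item[(F1)] $f_\tau[s,A]=1$ if \eqref{eq:event} is soluble with $(n+2)2^{-t_i}$ in place of $2^{-t_i}$.
\item[(F2)] If $f_\tau[s,A]>0$, then some $q\in\Z^n$ satisfies $|q_1|\geq2^{w_1-3}$, $|q_j|\leq2^{w_j+1}$ and $\|A_iq+\gamma_i\|\leq(n+3)2^{-t_i}$ for all $i,j$. In particular, $Pf_\tau(s)\ll1/\Delta(\tau)$.
\item[(F3)] $|f_\tau(hY)-f_\tau(Y)|\ll|h-I|_{k'}$ and $|f_\tau(Y+v)-f_\tau(Y)|\ll|a_\tau v|$.
\end{itemize}
We shall use repeatedly that taking a maximum of functions does not increase Lipschitz constants.

\section{Proof of Lemma \ref{lem:few}}\label{sec:few}

By permuting rows and columns, it suffices to treat the ordered times of level $k$. Since $k\geq\eps^{-1/2}$, we may assume that $k$ is large.

\subsection{Estimate for one function}
Suppose that, in either setting, $F\in\mc F(L)$, $\sup PF\ll p$ and $L\ll1/p$, where $k^{-N}\leq p\leq1$. Choose $M=2^l\asymp p^{-K}$ with $M\geq\max\{M_0,L^K\}$. Then $M\leq2^{k/4}$. By \eqref{eq:smooth} and Lemma \ref{lem:transfer},
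\begin{equation}\label{eq:one}
\nu_\gamma(F,\Omega_k)\ll\nu_\gamma(U_MF,\Omega_{k-l})\ll p\Vol\Omega_{k-l}+M^{-1/K}\Vol\Omega_k\ll p^{1-K\delta}\Vol\Omega_k.
\end{equation}
We shall divide the times into groups $\mc G$ and apply this to $F=\max_{\tau\in\mc G}f_\tau$. By (F1), $F[s,\cdot]=1$ on the $2^{-k}$-neighbourhood of $\bigcup_{\tau\in\mc G}E(\tau,\gamma)$. So \eqref{eq:one} bounds the contribution of $\mc G$.

\subsection{Approximation of the shift}
Let $t^*$ be the largest integer in $[0,k]$ with $Z(t^*)\leq2^{\theta k}$. Choose $1\leq r\leq2^{\theta k}$ and $b\in\Z$ with $|r\gamma_1-b|=\|r\gamma_1\|\leq2^{\theta k-t^*}$. Put
$$\eta:=\gamma_1-b/r,\qquad d=d(\tau):=t_1+\log_2|\eta|\in[-\infty,k].$$
We claim that
\begin{equation}\label{eq:Zd}
Z(t_1)\geq2^{\theta d}\qquad\text{if }d>0.
\end{equation}
This is clear if $t_1>t^*$. If $t_1\leq t^*$, then $d\leq\theta k$, and we show that even $Z(t_1)\geq2^d$. Otherwise there are integers $1\leq r'<2^d$ and $b'$ with $|r'\gamma_1-b'|<2^{d-t_1}$. By \eqref{eq:size},
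$$|r'b-rb'|\leq r'|r\gamma_1-b|+r|r'\gamma_1-b'|\leq2^{1+2\theta k-t_1}<1.$$
So $b'/r'=b/r$, and $|r'\gamma_1-b'|=r'|\eta|\geq2^{d-t_1}$, a contradiction.

\subsection{Conclusion}
The times with $d\leq0$ form a single group. For it we work in the rational setting, with the shift $(b/r,\gamma_2,\dotsc,\gamma_m)$. Since $|\eta|\leq2^{-t_1}$, property (F1) still applies to the neighbourhoods of the original sets $E(\tau,\gamma)$. There are $O(k^{N-2})$ times, so by \eqref{eq:size}, (F2) and (F3) we can take $p=\eps$ and $L\ll1$. This group covers a proportion $O(\eps^{1-K\delta})$ of $\Omega_k$.

By \eqref{eq:pi}, there are $O(k^{N-5/2})$ times with $0<d\leq\sqrt k$. We treat each of them alone, in the general setting, as its own reference time. We can take $p=\eps k^{2-N}$ and $L\asymp\Delta(\tau)$. Together they cover a proportion
$$\ll k^{N-5/2}(\eps k^{2-N})^{1-K\delta}\leq\eps^{1-K\delta}.$$

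Finally, let $D$ be a power of $2$ with $\sqrt k/2\leq D\leq k$. Cutting $\Z^{N-2}$ into cubes and using \eqref{eq:pi}, we split the times with $D<d\leq2D$ into $O((k/D)^{N-3})$ groups of diameter at most $\theta^2D$. Each group has $O(D^{N-2})$ members. We use the general setting, with any member $\tau$ as the reference time. By \eqref{eq:Zd} and \eqref{eq:size},
$$Z^\theta\geq2^{\theta^2D}\geq\Delta(\tau),$$
and so $|a_{\tau'}v|\leq Z^\theta|a_\tau v|$ for every member $\tau'$. Thus we can take $L\ll1$ and $p=\eps(D/k)^{N-2}$. All these groups together cover a proportion
$$\ll\eps^{1-K\delta}\sum_D(D/k)^{1-(N-2)K\delta}\ll\eps^{1-K\delta}.$$
This proves the lemma. \qed

\section{Proof of Lemma \ref{lem:many}}\label{sec:many}

\subsection{Choice of the times}
Consider the points $(t,w)\in(0,\infty)^N$ such that $t_1+w_1=1$, $\Sigma t=\Sigma w$, and $t_1>t_i$, $w_1>w_j$ for $i,j\geq2$. They form a non-empty open subset of an affine space on which $\pi$ is a coordinate system. Fix two such points $\vartheta,\vartheta'$ with first coordinates $\vartheta_1>\vartheta_1'$. We may assume that $\theta<(\vartheta_1-\vartheta_1')/4$. Let $t^*=\lfloor(\vartheta_1+\vartheta_1')k/2\rfloor$, and let $0<\rho\leq\theta^2/2$ be a small constant.

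Let $\mc G$ be the set of times with level in $(k-1/\eps,k]$ that lie within distance $\rho k$ of $k\vartheta$ if $Z(t^*)>2^{\theta k}$, and within distance $\rho k$ of $k\vartheta'$ otherwise. For large $k$ these times are ordered, and all their coordinates are $\gg k$. Near $k\vartheta$ or $k\vartheta'$ we can prescribe the level and $\pi(\tau)$ freely, except that for $m=1$ the entry $t_1$ must be a value of $\sigma$. These values have gaps at most $N$. Hence $\mc G$ contains a time of level $k$, and
$$\#\mc G\asymp k^{N-2}/\eps,\qquad\sum_{\tau\in\mc G}\Delta(\tau)^{-1}\asymp1.$$

If $Z(t^*)>2^{\theta k}$, we put $\gamma^*=\gamma$ and use the general setting, with a reference time $\tau\in\mc G$ of level $k$. Then $t_1\geq t^*$, so $Z^\theta\geq2^{\theta^2k}\geq\max\{2^{2\rho k},\Delta(\tau)\}$.

Otherwise there is a fraction $b/r$ with $r\leq2^{\theta k}$ and $|\gamma_1-b/r|\leq2^{\theta k-t^*}\leq2^{-t_1}$ for all $\tau\in\mc G$. We then use the rational setting with the shift $\gamma^*=(b/r,\gamma_2,\dotsc,\gamma_m)$.

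In both cases, by (F3), the function $F:=\max_{\tau\in\mc G}f_\tau$ lies in $\mc F(L)$ with $L\ll2^{1/\eps}$. From now on $F[s,A]$ and $PF$ refer to $\gamma^*$.

\subsection{A second moment}
Let $\mc N(A)$ be the number of pairs $(\tau,q)$ with $\tau\in\mc G$, $2^{w_j-1}\leq q_j<2^{w_j}$ and $\|A_iq+\gamma^*_i\|\leq2^{-t_i}$ for all $i,j$. Then $\int_\T\mc N\asymp1$. We show that $\int_\T\mc N^2\ll1$.

Two pairs $(\tau,q)$, $(\tau',q')$ with $q,q'$ linearly independent define independent events. These contribute $O(1)$ in total. In the remaining case we may write $q=aq_0$ and $q'=bq_0$, with $q_0\in\Z^n$ and, by symmetry, coprime integers $a\geq b\geq1$.

For $\zeta\in\R$ and $0<\alpha,\alpha'<1/2$, the set $\{x\in\R/\Z:\|ax+\zeta\|\leq\alpha,\ \|bx+\zeta\|\leq\alpha'\}$ is covered by $O(1+b\alpha+a\alpha')$ intervals of length $2\min\{\alpha/a,\alpha'/b\}$. So its measure is $O(\alpha\alpha'+\min\{\alpha/a,\alpha'/b\})$. We apply this to each $x=A_iq_0$. With $\beta_i:=\min\{1,2^{t_i-t_i'}a/b\}$, the two events meet in a set of measure
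$$\ll2^{-\Sigma t}\prod_{i=1}^m\Big(2^{-t_i'}+\frac{\beta_i}a\Big)\ll2^{-\Sigma t}\Big(2^{-\Sigma t'}+\frac{2^{-\min_it_i'}}a+\frac{\beta_1\dotsm\beta_m}{a^m}\Big).$$

The first term sums to $O(1)$. For the other two, note that $a\leq2^k$, that for given $\tau$ and $a$ there are at most $2^{\Sigma w}a^{-n}$ vectors $q$, and that $q,a,b$ determine $w'$ and hence $\Sigma t'$. Since $\min_it_i'\gg k$, the second term sums to $O(k^{m+1}2^{-c'k})=O(1)$, for some constant $c'>0$.

For the third term, the numbers $z_i=t_i'-t_i-\log_2(a/b)$ have a fixed sum, of size $O(1+\log(a/b))$. Moreover $\prod_i\beta_i=2^{-\sum_i\max\{z_i,0\}}$. Therefore $\sum_{t'}\prod_i\beta_i\ll(1+\log(a/b))^{m-1}$, and the sum of this over $b\leq a$ is $O(a)$. So the third term sums to
$$\ll\sum_{\tau\in\mc G}\Delta(\tau)^{-1}\sum_{a\geq1}a^{1-m-n}\ll1.$$

By the Cauchy--Schwarz inequality and (F1), there is a constant $p_0>0$ such that $PF(s)\geq2p_0$ for all $s\in S_0$.

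\subsection{Conclusion}
Suppose that $F[s,A']>0$ for some $A'\in\Omega_k$, and take $A\in X(Q_0)$ within $2^{-k}$ of $A'$. By (F2) there is a vector $q$ with $\log|q|\gg k$ and $\Phi_\gamma(A,q)\ll\eps$. This is impossible when $C_3$ and $k$ are large. Hence $F[s,\cdot]$ vanishes on $\Omega_k$.

Choose $M=2^l\geq\max\{M_0,L^K,p_0^{-K}\}$ with $l\ll1/\eps$. If $A\in\Omega_k$ and $|B|\leq M2^{-k}$, then $A+B_s\in\Omega_{k-l-2}$. For large $k$, Lemma \ref{lem:transfer} now gives
$$p_0\Vol\Omega_k\leq\nu_{\gamma^*}(U_MF,\Omega_k)\leq\nu_{\gamma^*}(F,\Omega_{k-l-2})\leq\Vol\Omega_{k-l-2}-\Vol\Omega_k.$$
This is the assertion, with $l+2$ in place of $l$. \qed

\section{Proof of Lemma \ref{lem:transfer}}\label{sec:transfer}

We deduce the lemma from the following estimate on the whole torus, which is proved in Section \ref{sec:mix}.

\begin{lem}\label{lem:mix}
If $\theta$ is small enough, there is a constant $\kappa>0$ such that, in both settings,
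$$\mc D_M(F,\T)\ll LM^{-\kappa}\qquad\text{for }F\in\mc F(L)\text{ and }1\leq M\leq2^k.$$
\end{lem}

Take an integer $K\geq4/\kappa$, let $\delta_0\leq1/(20K^2)$, and let $M_0$ be large. For $M$ and $F$ as in Lemma \ref{lem:transfer}, we have
\begin{equation}\label{eq:global}
\mc D_M(F,\T)\leq M^{-2/K},\qquad\mc D_{M^2}(F,\T)\leq M^{-2/K}.
\end{equation}
We use downward induction on $l$, for all $F$ at once. If $M^{5K}>2^{k/4}$, then $M^{-1/K}\leq2^{-\delta_0k}\leq\Vol\Omega_k$, and \eqref{eq:global} is enough.

Otherwise put $M'=M^{5K}$, $\Omega'=\Omega_{k-5Kl}$ and $G=|U_MF-U_{M^2}F|$. For large $M_0$ we have $G\in\mc F(M^5)=\mc F(M'^{1/K})$. By \eqref{eq:global}, $\nu_\gamma(G)\leq2M^{-2/K}$. Also $\Vol\Omega'\leq2M^{1/(4K)}\Vol\Omega_k$. Using \eqref{eq:smooth} and the induction hypothesis for $G$ and $M'$, we find
$$\nu_\gamma(G,\Omega_{k-l})\ll\nu_\gamma(U_{M'}G,\Omega')\leq\nu_\gamma(G)\Vol\Omega'+\mc D_{M'}(G,\Omega')\ll M^{-7/(4K)}\Vol\Omega_k.$$
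The induction hypothesis for $F$ and $M^2$ now gives
$$\mc D_M(F,\Omega_{k-l})\leq\nu_\gamma(G,\Omega_{k-l})+\mc D_{M^2}(F,\Omega_{k-2l})\ll M^{-7/(4K)}\Vol\Omega_k.$$
The implied constant does not depend on $M_0$, so the induction closes when $M_0$ is large. \qed

\section{Proof of Lemma \ref{lem:mix}}\label{sec:mix}

\subsection{The spectral gap}
We use two kinds of $H$-invariant probability measure on grids.

If $r\gamma_1\in\Z$, the principal congruence subgroup $\Gamma(r)$ of $\Gamma$ fixes $Y_\gamma$, because $(h-I)(\gamma,0)=\gamma_1(h-I)e_1$ for $h\in H$. This requires nothing of $\gamma_2,\dotsc,\gamma_m$. We let $\mu_\gamma$ be the image of the invariant probability measure on $H/\Gamma(r)$ under $h\mapsto hY_\gamma$.

Next, let $W$ be the $H$-invariant subspace $\{y_2=\dots=y_n=0\}$ of $\R^N$. We let $\mu_\infty$ be the invariant probability measure on the orbit of $\Z^N$ under $H\ltimes W$, where $W$ acts by translations.

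We claim that if $\mu$ is one of these measures and $F$ satisfies \eqref{eq:lip}, then
\begin{equation}\label{eq:gap}
\mu\big(|U_MF-\mu(F)|\big)\ll LM^{-1/6},
\end{equation}
uniformly in $r$. We need three known facts.
\begin{itemize}
\item A unitary representation of $\textup{SL}_2(\R)\ltimes\R^2$ without non-zero $\R^2$-invariant vectors restricts to a tempered representation of $\textup{SL}_2(\R)$ \cite[Chapter V, \S3.3]{HT}.
\item The non-zero spectrum of the Laplacian on a congruence quotient of the upper half-plane lies in $[3/16,\infty)$ \cite{Se}. Hence the mean-zero part of $L^2$ of a congruence quotient of $\textup{SL}_2(\R)$ is almost $L^4$.
\item In a tempered or almost $L^4$ representation, unit $\textup{SO}(2)$-eigenvectors $f,f'$ satisfy $|\langle gf,f'\rangle|\leq\Xi(g)^{1/2}\ll|g|^{-1/3}$, where $\Xi$ is the Harish-Chandra function \cite{CHH}.
\end{itemize}

The unipotent radical of $H$, or of $H\ltimes W$, is generated by copies of $\R^2$ on which $\textup{SL}_2(\R)$ acts by the standard representation, up to isomorphism. There is one for each row $i\geq2$, one for each column $j\geq2$, and in the second case also the group of translations of $(x_1,y_1)$. Consider the $L^2$ space of the homogeneous space defining $\mu$. The orthogonal complement of the vectors fixed by one of these copies is a tempered representation of $\textup{SL}_2(\R)$. Orthogonal projection maps the complement of the vectors fixed by the whole radical injectively and equivariantly into the direct sum of these spaces, so it is tempered too. The vectors fixed by the radical form the $L^2$ space of a congruence quotient of $\textup{SL}_2(\R)$. Hence the third fact applies to the whole mean-zero subspace.

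Now let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ act through the element $\left(\begin{smallmatrix}a&2^{-k}b\\2^kc&d\end{smallmatrix}\right)$ of $\textup{SL}_2(\R)\subset H$. Decompose $f=F-\mu(F)$ as $\sum_{j\in\Z}f_j$ according to the characters of $\textup{SO}(2)$. By \eqref{eq:lip} we have $\sum_j(1+j^2)\|f_j\|_2^2\ll L^2$, and so $\sum_j\|f_j\|_2\ll L$. Thus $|\langle gf,f\rangle|\ll L^2|g|^{-1/3}$. It follows that the average of $f$ over the entry $B_{11}\in[-M2^{-k},M2^{-k}]$ has $L^2$ norm $O(LM^{-1/6})$. Averaging over the other entries of $B$ does not increase this norm. This proves \eqref{eq:gap}.

\subsection{Thickening}
We compare $\nu_\gamma$ with $\mu_\gamma$ by Margulis' thickening argument, as in \cite{KM}. Let $r\gamma_1\in\Z$, with $r\geq1$ arbitrary, and let $G$ satisfy \eqref{eq:lip}. For $|\omega|\leq1$ we have $G(u^-(\omega)Y)=G(Y)+O(L2^{-k})$. The elements $u^-(\omega)su(A)$ with $|\omega|\leq1$, $s\in S_0$ and $A\in[0,1]^{m\times n}$ form a fixed compact set, which meets each coset of $\Gamma$ in $O(1)$ points. Since $[\Gamma:\Gamma(r)]\leq r^{N^2}$, we obtain
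\begin{equation}\label{eq:thick}
\nu_\gamma(G)\ll r^{N^2}\mu_\gamma(G)+L2^{-k}.
\end{equation}
Apply this to $|U_MF-\mu_\gamma(F)|$, whose Lipschitz constant is $O(M^2L)$. By \eqref{eq:gap}, every $F$ satisfying \eqref{eq:lip} has
\begin{equation}\label{eq:crude}
\nu_\gamma\big(|U_MF-\mu_\gamma(F)|\big)\ll r^{N^2}LM^{-1/6}\qquad(1\leq M\leq2^{k/3}).
\end{equation}

We also record two elementary facts. Since $PU_MF=PF$, every measurable function $c(s)$ satisfies
\begin{equation}\label{eq:const}
\mc D_M(F,\T)\leq2\int_{S_0}\int_\T\big|U_MF[s,A]-c(s)\big|\,dA\,ds.
\end{equation}
Since $U_MF=U_MU_{M'}F+O(M'/M)$, we have
\begin{equation}\label{eq:mono}
\mc D_M(F,\T)\leq\mc D_{M'}(F,\T)+O(M'/M)\qquad(1\leq M'\leq M).
\end{equation}

\subsection{The rational setting}
Here $r^{N^2}\leq2^{k/36}$. Taking $M=2^{k/3}$ in \eqref{eq:crude}, we see that
$$|\nu_\gamma(G)-\mu_\gamma(G)|\ll L'2^{-k/36}\qquad\text{for }G\in\mc F(L').$$
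Apply this to $G=|U_{M'}F-\mu_\gamma(F)|$, where $M'=M^{1/100}\leq2^{k/100}$. By \eqref{eq:gap} and \eqref{eq:const},
$$\mc D_{M'}(F,\T)\ll LM'^{-1/6}+LM'^22^{-k/36}\ll LM'^{-1/6}.$$
Now \eqref{eq:mono} gives the assertion.

\subsection{The general setting}
We give one estimate for $M$ small and one for $M$ large compared with $Z$. The first depends on the following lemma, which is proved in Section \ref{sec:fibre}.

\begin{lem}\label{lem:fibre}
There is a constant $\kappa_1\in(0,1)$ with the following property. Let $\gamma,k,\tau,Z$ be as in the general setting, and let $L\geq\Delta(\tau)$. If $G$ takes values in $[0,1]$, satisfies \eqref{eq:lip}, and has $|G(Y+v)-G(Y)|\leq L|a_\tau v|$ for all $Y$ and $v$, then
$$\nu_\gamma(G)\ll\mu_\infty(G)+LZ^{-\kappa_1}.$$
\end{lem}

Assume that $\theta\leq\kappa_1/2$. We apply the lemma to $|U_MF-\mu_\infty(F)|$, with a constant multiple of $M^2LZ^\theta$ in place of $L$. By \eqref{eq:gap} and \eqref{eq:const},
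\begin{equation}\label{eq:short}
\mc D_M(F,\T)\ll LM^{-1/6}\qquad(1\leq M\leq Z^{\kappa_1/6}).
\end{equation}

For the second estimate write $\gamma_1=b/r+\eta$, with $r\leq Z$ and $|\eta|\leq Z2^{-t_1}$. Put $\gamma^*=(b/r,\gamma_2,\dotsc,\gamma_m)$. Then
$$su(A)Y_\gamma=su(A)Y_{\gamma^*}+z(s),\qquad z(s):=\eta se_1\in\R^m\times\{0\},\qquad|a_\tau z(s)|\ll Z.$$
Let $0<\varrho\leq1$. Choose $O((Z/\varrho)^m)$ points $z$ of $z(S_0)$ so that every $s\in S_0$ has $|a_\tau(z(s)-z)|\leq\varrho$ for one of them. For such $s$ and $z$, and with $F_z(Y):=F(Y+z)$, we have
$$U_MF(su(A)Y_\gamma)=U_MF_z(su(A)Y_{\gamma^*})+O(LZ\varrho),$$
because $u(B)$ fixes $\R^m\times\{0\}$ pointwise. The identity $hY+z=h(Y+z)-(h-I)z$, together with \eqref{eq:conj}, shows that $F_z$ satisfies \eqref{eq:lip} with constant $O(LZ^2)$.

We apply \eqref{eq:crude} to each $F_z$, with the shift $\gamma^*$, and sum over $z$. By \eqref{eq:const},
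$$\mc D_M(F,\T)\ll LZ\varrho+(Z/\varrho)^mZ^{N^2+2}LM^{-1/6}.$$
Taking $\varrho=M^{-\kappa_2}$, where $\kappa_2=1/(6m+6)$, and putting $C_4=N^2+m+2$, we get
\begin{equation}\label{eq:long}
\mc D_M(F,\T)\ll LZ^{C_4}M^{-\kappa_2}\qquad(1\leq M\leq2^{k/3}).
\end{equation}

Now let $1\leq M\leq2^k$. If $Z^{C_4}\leq M^{\kappa_2/6}$, use \eqref{eq:long} at $M'=M^{1/3}$. Otherwise use \eqref{eq:short} at $M'=M^{\kappa_1\kappa_2/(36C_4)}$. In either case \eqref{eq:mono} completes the proof. \qed

\section{Proof of Lemma \ref{lem:fibre}}\label{sec:fibre}

Put $Q=Z^{1/2}$ and $R=Z^{\kappa_1}$, where $\kappa_1\leq1/(6N)$ will be chosen at the end. Exponents written $O(1)$ do not depend on $\kappa_1$. The lemma is trivial unless $R$ is large and $L\leq R$, so we assume both. Then
\begin{equation}\label{eq:params}
\Delta(\tau)\leq R,\qquad R^{N+1}\leq Q^2\leq2^{t_1},\qquad R^2\leq2^{w_1}.
\end{equation}

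If $Y$ is a translate of a lattice $\Lambda\in H\Z^N$, let $\overline G(Y)$ be the mean of $G(Y+v)$ over $v$ in the torus $W/(W\cap\Lambda)$. The function $\overline G$ satisfies the same Lipschitz conditions as $G$. Since $(\gamma,0)\in W$, inequality \eqref{eq:thick} for the zero shift gives
$$\nu_\gamma(\overline G)=\nu_0(\overline G)\ll\mu_0(\overline G)+L2^{-k}=\mu_\infty(G)+L2^{-k}.$$
It is therefore enough to show that
\begin{equation}\label{eq:goal}
\nu_\gamma(G)=\nu_\gamma(\overline G)+O(L/R).
\end{equation}

\subsection{A random perturbation}
Let $\mc B$ be the box $\{|x_i|\leq2^{-t_i}/R,\ |y_j|\leq Q2^{-t_1}/R\}$ in $\R^N$. Choose, independently and uniformly,
$$s\in S_0,\qquad A\in[0,1)^{m\times n},\qquad|\omega|\leq Q/R,\qquad|B|\leq1/Q,\qquad v\in\mc B.$$
Put
$$h=u^-(\omega)su(A),\qquad Y'=hY_\gamma+v,\qquad Y''=u(B)Y',$$
and let $\mc R\subset H$ be the set of possible values of $h$.

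Let $J$ be the $n\times m$ matrix whose only non-zero entry is $J_{11}=1$. With $B'=(I+\omega BJ)^{-1}B$ we have
$$u(B)u^-(\omega)=h'u(B'),\qquad h'=\begin{pmatrix}I+\omega BJ&0\\\omega J&I-\omega JB'\end{pmatrix}\in H.$$
Here $|h'-I|_k\ll1/R$. Also $|a_\tau u(B)v|\ll1/R$. When all variables but $A$ are fixed, $u(B')su(A)Y_\gamma$ has the same law as $su(A)Y_\gamma$. Hence
\begin{equation}\label{eq:perturb}
\E\,G(Y'')=\nu_\gamma(G)+O(L/R),\qquad\E\,\overline G(Y'')=\nu_\gamma(\overline G)+O(L/R).
\end{equation}

\subsection{Fourier expansion}
For $\xi=(\xi',\xi'')\in\R^m\times\R^n$ in the dual lattice $\Lambda^*$, let $\widehat G(\Lambda,\xi)$ be the Fourier coefficient of $z\mapsto G(\Lambda+z)$. Its modulus is at most $1$. Fix a Schwartz probability density $\psi$ on $\R^N$ whose Fourier transform is supported in $[-1,1]^N$. Convolving with a rescaling of $\psi$ gives
$$G(\Lambda+z)=\sum_{\xi\in\Lambda^*}\widehat\psi(a_\tau^{-1}\xi/R)\,\widehat G(\Lambda,\xi)\,e^{2\pi i\xi\cdot z}+O(L/R).$$
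Only frequencies with
\begin{equation}\label{eq:box}
|\xi_i'|\leq R2^{t_i},\qquad|\xi_j''|\leq R2^{-w_j}
\end{equation}
occur. We split the sum as $G_0+G_1+G_2$. The part $G_0$ contains the frequencies orthogonal to $W$, the part $G_1$ contains those with $|\xi_1'|\geq2^{t_1}R^{-N-1}$, and $G_2$ contains the rest.

The function $G_0$ is the same convolution applied to $\overline G$, so $G_0=\overline G+O(L/R)$. By \eqref{eq:perturb}, it remains to show that $\E\,G_1(Y'')$ and $\E\,G_2(Y'')$ are $O(1/R)$.

\subsection{Estimate of $G_2$}
We bound $|G_2|$ by the number of its frequencies. Fix $B,\omega,s$ and put $h_0=h's$. The lattice of $Y''$ has the law of $h_0u(A)\Z^N$. The vectors $\xi$ dual to this lattice are given by
$$h_0^{\top}\xi=(p,\zeta),\qquad p\in\Z^m,\quad\zeta\in\Z^n-A^{\top}p.$$
By \eqref{eq:conj} and \eqref{eq:box}, we need only consider $|p_i|\ll R2^{t_i}$ and $|\zeta_j|\ll R2^{-w_j}$.

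If $p=0$, then $\zeta_1$ is an integer, so it vanishes by \eqref{eq:params}. Then $\xi\perp W$, and $\xi$ does not occur in $G_2$.

If $p\neq0$, averaging over $A$ turns the sum over $\zeta$ into an integral over $\R^n$. The coordinate $\xi_1'=(p,\zeta)\cdot h_0^{-1}e_1$ is an affine function of $p_1$ with slope $\asymp1$. So for given $\zeta,p_2,\dotsc,p_m$ there are $O(2^{t_1}R^{-N-1})$ admissible values of $p_1$. Therefore
$$\E|G_2(Y'')|\ll R^{N-1}\Delta(\tau)R^{-N-1}\leq1/R.$$

\subsection{Estimate of $G_1$}
Let $\Psi(Y)$ be the mean of $G_1(u(B)Y)$ over $|B|\leq1/Q$, so that $\E\,G_1(Y'')=\E\,\Psi(Y')$. We first show that
\begin{equation}\label{eq:parseval}
\int_{\R^N/\Lambda}|\Psi(\Lambda+z)|^2\,dz\ll R^{O(1)}\Vol\mc B\qquad(\Lambda=h\Z^N,\ h\in\mc R).
\end{equation}
Let $c(\xi)$, for $\xi\in\Lambda^*$, be the Fourier coefficients of $z\mapsto\Psi(\Lambda+z)$. They vanish unless $|\xi_1'|\geq2^{t_1}R^{-N-1}$. Moreover, $|c(\xi)|$ is at most the probability that $(\xi',\xi''-B^{\top}\xi')$ satisfies \eqref{eq:box}. Varying only the first row of $B$, and using $\Delta(\tau)\leq R$, we get
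$$|c(\xi)|\leq\prod_{j=1}^n\frac{QR2^{-w_j}}{|\xi_1'|}\ll R^{O(1)}\Vol\mc B.$$

The coefficients are supported in a box $|\xi_i'|\leq R2^{t_i}$, $|\xi_j''|\ll R2^{t_1}/Q$, which has volume $\asymp1/\Vol\mc B$. We count the points of $\Lambda^*$ in this box using the shape of $h$. The coordinates $\xi_i'$ with $i\geq2$ are integers. Given these, $(\xi_1',\xi_1'')$ lies in a translate of a planar unimodular lattice with a fundamental domain of diameter $O(Q)$, and $Q\leq2^{t_1}/Q$. Given all these, each $\xi_j''$ with $j\geq2$ lies in a translate of $\Z$. So the box contains $O(1/\Vol\mc B)$ points of $\Lambda^*$, and Parseval's identity gives \eqref{eq:parseval}.

Next we show that the map $(h,v)\mapsto hY_\gamma+v$ is $O(1)$-to-one on $\mc R\times\mc B$. This is where the definition of $Z$ enters. Suppose that $hY_\gamma+v=h_1Y_\gamma+v_1$, with $h_1=u^-(\omega_1)s_1u(\widetilde A)$. Then $\Theta:=h^{-1}h_1$ lies in $\Gamma$, and
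$$(\Theta-I)(\gamma,0)\in\Z^N+h^{-1}(v-v_1).$$
Let $r\in\Z$ be the lower left entry of the $\textup{SL}_2$-component of $\Theta$. We have $|r|\asymp|\omega-\omega_1|\ll Q$. The $y_1$-coordinate of the last display gives $\|r\gamma_1\|\ll Q2^{-t_1}$. Since $Z(t_1)=Q^2$ and $Q$ is large, this forces $r=0$, that is, $\omega=\omega_1$. Hence $\Theta=u(-A)s^{-1}s_1u(\widetilde A)$ lies in a fixed compact set, which leaves $O(1)$ choices for $h_1$.

Given $h_1$, the vector $v_1$ is unique. Indeed, let $h_1(p,q)\in\mc B-\mc B$ with $(p,q)\in\Z^N$. First, $q_j=0$ for $j\geq2$. Then $|(p_1,q_1)|\ll Q2^{-t_1}/R$, so $p_1=q_1=0$. Finally $|p_i|\leq2/R$, so $p=0$.

Equip the space of grids with the probability measure given by Haar measure on $H/\Gamma$ and Lebesgue measure on the fibres $\R^N/\Lambda$. The map above locally carries the product of Haar and Lebesgue measure to this measure. The pair $(h,v)$ has density $O(R/(Q\Vol\mc B))$ with respect to the product measure, so the density of $Y'$ obeys the same bound. It is supported over the lattices $h\Z^N$ with $h\in\mc R$. By \eqref{eq:parseval},
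$$\E|\Psi(Y')|^2\ll R^{O(1)}/Q.$$
For $\kappa_1$ small enough the right-hand side is at most $R^{-2}$. Thus $\E\,G_1(Y'')=O(1/R)$. This proves \eqref{eq:goal}, and with it the lemma. \qed

\end{document}
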